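\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\e{\varepsilon}
\def\cD{{\cal D}}
\def\cL{{\cal L}}
\def\cM{{\cal M}}
\def\cT{{\cal T}}
\def\cZ{{\cal Z}}
\def\sep{\mathop{\rm sep}\nolimits}
\def\dist{\mathop{\rm dist}\nolimits}
\def\proof{\noindent{\underline{\sf Proof}}\hspace{2mm}}
\def\qed{{\hfill{\em q.e.d.}}\par\vspace{2mm}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Infinitely many positive standing waves for Schr\"odinger
equations with competing coefficients of arbitrary size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small {\sc \noindent Abstract.} -
We consider $-\Delta u+a(x)u+b(x)u^q-u^p=0$, $u\in H^1(\R^N)$, where
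$N\ge2$, $1<q\le p$, $p$ is subcritical, $\inf a>0$, and
$a(x)\to a_\infty$, $b(x)\to0$ at infinity. For $a\le a_\infty$, Cerami
and Molle found infinitely many positive solutions when $b\ge 0$ decays
slowly in a wide cone and $|b|_\infty$ is small. We remove the smallness
condition, the sign conditions and the restriction on the cone, for
coefficients such that $b$ decays more slowly than every exponential in
the cone and $(a-a_\infty)^++b^+=o(|x|^{-1}\log|x|)$. No symmetry is
assumed. For $b=0$, the general form of the result proves the conjecture
of Wei and Yan on nonradial potentials, in every dimension and for the
whole range of exponents.
}

\section{Introduction}

This paper is concerned with the number of positive solutions of
$$
(P)\qquad\left\{\begin{array}{l}
-\Delta u+a(x)u+b(x)u^q-u^p=0\quad\mbox{in }\R^N\\
u\in H^1(\R^N),
\end{array}\right.
$$
where $N\ge2$, $1<q\le p$, and $p<\frac{N+2}{N-2}$ if $N\ge3$. The
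coefficients have no symmetry and satisfy
$$
(h_1)\qquad a,b\in L^\infty(\R^N),\quad a_0:=\inf_{\R^N}a>0,\quad
\lim_{|x|\to\infty}a(x)=a_\infty,\quad \lim_{|x|\to\infty}b(x)=0.
$$
The problem is variational but not compact. Palais-Smale sequences can
lose at infinity any number of ``bumps'', that is, copies of the positive
radial solution $w$ of
$$
(P_\infty)\qquad -\Delta u+a_\infty u=u^p,\qquad u\in H^1(\R^N).
$$

We first recall what is known for $b=0$. If $a\le a_\infty$ there is a
ground state \cite{L}. Otherwise a positive solution can be found at a
higher level when $a-a_\infty$ has a suitable exponential bound from
above \cite{BLi,BL}. Wei and Yan \cite{WY} discovered that there are
infinitely many positive solutions when $a$ is radial and
\beq\label{WY}
a(x)=a_\infty+\frac{A}{|x|^m}+O\Big(\frac1{|x|^{m+\sigma}}\Big)
\ \mbox{ as }|x|\to\infty,\qquad A>0,\ m>1,\ \sigma>0.
\eeq
They conjectured that (\ref{WY}) suffices without symmetry (see the
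statement in \cite[Section 1]{DWY}). Del Pino, Wei and Yao \cite{DWY}
proved this for $N=2$ under the restrictions
\beq\label{restr}
\min\Big\{1,\frac{p-1}2\Big\}\,m>2,\qquad\sigma>2,
\eeq
which they can partly relax if (\ref{WY}) may be differentiated. Very
recently He, Liu, Wang and Wu \cite{HLWW} treated $N\ge3$, again under
(\ref{restr}). A variational approach to the planar case is in \cite{DS}.

A second line of research asks for slow decay instead of an expansion.
Cerami, Passaseo and Solimini \cite{CPS} obtained infinitely many
positive solutions when $a-a_\infty\ge0$ decays slowly and is globally
small; see also \cite{AW}, and \cite{CMP} for potentials with dips. Molle
and Passaseo \cite{MP} need no smallness, and assume that
$(a-a_\infty)e^{\eta|x|}\to+\infty$ for all $\eta>0$ and that the
oscillation of $a$ on the sphere $|x|=r$ is exponentially small in $r$.
(The abstract of their earlier note \cite{MP0} mentions only the first of
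these conditions; the theorem proved in \cite{MP} requires both.)

In all these multiplicity results $a$ lies above its limit. Cerami and
Molle \cite{CM} showed that, when $a\le a_\infty$ and $q<p$, a
coefficient $b\ge0$ can take over this role. They assume that, for some
$\eta\in(0,\sqrt{a_0})$, one has $a_\infty-a\le ce^{-\eta|x|}$ and
$b\,e^{\eta|x|}\to+\infty$ in a cone containing a ball of radius $1/2$
centred on the unit sphere. They conclude that $(P)$ has infinitely many
positive solutions, provided that $|b|_\infty$ is below a threshold,
which is not explicit.

Our aim is to dispense with this threshold. In its place we use a
condition which concerns only the behaviour at infinity:
$$
(h_2)\qquad \liminf_{r\to\infty}\ \frac r{\log r}\
\sup_{|x|\ge r}\big[(a(x)-a_\infty)^++b^+(x)\big]=0.
$$
It holds, for instance, if $a\le a_\infty$ and $b(x)\le C/(1+|x|)$, with
$C$ as large as we please.

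\begin{teo}\label{T1}
Let $(h_1)$ and $(h_2)$ hold. Assume that there are a nonempty open cone
$\cD$ with vertex at the origin and constants $c,\eta_0>0$ such that
$$
(h_3)\qquad a_\infty-a(x)\le c\,e^{-\eta_0|x|}\ \ \forall x\in\cD,\qquad
\lim_{|x|\to\infty,\ x\in\cD}b(x)\,e^{\eta|x|}=+\infty\ \ \forall\eta>0.
$$
Then $(P)$ has infinitely many positive solutions.
\end{teo}

The cone may be arbitrarily narrow, and on any bounded set the
coefficients are subject only to $(h_1)$.

Theorem \ref{T1} follows from a more general statement, in which the two
coefficients may compete at the same order. What matters is the sign of
one linear combination of them. As suggested by condition $(h_4')$ of
\cite{CM}, it is enough to control it on a sequence of balls:

\vspace{2mm}
\noindent$(h_4)$\quad {\em there are $\rho_n\to+\infty$ and
$\zeta_n\in\R^N$, $|\zeta_n|\ge2\rho_n$, such that the numbers
$$
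\alpha_n=\inf_{B_{\rho_n}(\zeta_n)}(a-a_\infty),\quad
\beta_n=\inf_{B_{\rho_n}(\zeta_n)}b,\quad
\gamma_n=\frac{\alpha_n}2\int_{\R^N}w^2+\frac{\beta_n}{q+1}\int_{\R^N}w^{q+1}
$$
satisfy
$$
\gamma_n>0,\qquad
\lim_{n\to\infty}\frac{\alpha_n^2+\beta_n^2+e^{-\eta\rho_n}}{\gamma_n}=0
\quad\forall\eta>0.
$$}
We write $I$ for the action functional of $(P)$ and $m_\infty$ for the
action of $w$ in $(P_\infty)$.

\begin{teo}\label{T2}
Let $(h_1)$, $(h_2)$ and $(h_4)$ hold. Then there are positive solutions
$u_h$ of $(P)$ and integers $\ell_h$ such that
$$
I(u_h)>\ell_h\,m_\infty,\qquad
\lim_{h\to\infty}\big(I(u_h)-\ell_h\,m_\infty\big)=0.
$$
In particular, $(P)$ has infinitely many positive solutions, with pairwise
distinct actions.
\end{teo}

\begin{cor}\label{C}
Let $b=0$ and let $(h_1)$, $(h_2)$ hold. If
$(a(x)-a_\infty)e^{\eta|x|}\to+\infty$ for all $\eta>0$ as $|x|\to\infty$
in some nonempty open cone, then $(P)$ has infinitely many positive
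solutions. This applies to every potential as in $(h_1)$ such that
$$
a(x)=a_\infty+(A+o(1))\,|x|^{-m},\qquad A>0,\ m\ge1.
$$
Hence the conjecture of Wei and Yan is true for all $N\ge2$ and all
subcritical $p$.
\end{cor}

Two limitations should be pointed out. First, our theorems do not contain
those of \cite{CM,CPS,MP}. Those papers do not need $(h_2)$, and for small
coefficients \cite{CM,CPS} allow a fixed exponential rate of decay.
Second, unlike the constructions quoted above, ours does not count the
bumps of the solutions, and we do not claim that $\ell_h\to\infty$.

The idea of the proof is the following. We place $k$ bumps on a variable
circle. Unless the radius is at least of order $k\log k$, their
interaction is strong. On the remaining circles, by $(h_2)$, the action is
at most $km_\infty+\e_k$ with $\e_k$ small. When $k$ is a power of $2$,
this family has odd intersection number with a set of $k$-bump functions
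concentrated in one of the balls in $(h_4)$, on which the action is
strictly larger than $km_\infty$. So there is a Palais-Smale sequence at a
level in $(km_\infty,km_\infty+\e_k]$. We do not need it to converge. Each
bump lost at infinity carries away exactly $m_\infty$, so the small
positive excess over $km_\infty$ remains in the weak limit, and it
distinguishes infinitely many solutions from each other.

Several ingredients come from earlier work. Rings of many bumps are the
ansatz of \cite{WY}. Combining a large number of bumps with mod $2$
topology goes back to Bahri and Coron \cite{BC} and, for scalar field
equations, to \cite{BL}. Gluing bumps by taking their maximum is a device
used in \cite{CM,MP}. The configurations of $2^j$ points in Lemma
\ref{Ltree} are classical in topology \cite{Hu}, and the parity count is
the one behind Gromov's Borsuk-Ulam type theorem \cite{G,KV}.

Section 2 contains the variational setting and the topological tools. In
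Section 3 the action is estimated from above on rings, and in Section 4
from below near sums of distant bumps. The theorems are proved in Section
5, and the appendix gives examples.

\section{Variational framework, known facts, tools}

The change of variables $u(x)=a_\infty^{1/(p-1)}v(\sqrt{a_\infty}\,x)$
preserves our assumptions, since it multiplies all the $\gamma_n$ by one
positive constant. So from now on $a_\infty=1$; in particular $a_0\le1$.
We use the following notation.
\begin{itemize}
\item $V=a-1$. Suprema and infima of the coefficients are essential ones.
\item $(u,v)=\int(\nabla u\cdot\nabla v+uv)$ and $\|u\|$ are the scalar
product and the norm of $H^1=H^1(\R^N)$, and $|u|_s$ is the norm of
$L^s(\R^N)$. Integrals are over $\R^N$ unless otherwise stated.
\item $w_y=w(\cdot-y)$, and $w(r)$ is the value of $w$ on $|x|=r$.
\item $\sep(y)=\min_{i\ne l}|y_i-y_l|$ for
$y=(y_1,\ldots,y_k)\in(\R^N)^k$.
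\item $c,C,C_i$ are positive constants.
\end{itemize}

The functionals
$$
I_\infty(u)=\frac12\|u\|^2-\frac1{p+1}\int(u^+)^{p+1},\qquad
I(u)=I_\infty(u)+\frac12\int Vu^2+\frac1{q+1}\int b\,(u^+)^{q+1}
$$
are of class $C^2$ on $H^1$, and $m_\infty=I_\infty(w)>0$. By testing with
$u^-$, elliptic regularity and the strong maximum principle, their nonzero
critical points are the positive solutions of $(P_\infty)$ and $(P)$.

The next lemma is well known; see \cite{GNN,K}, and
\cite[Lemma 3.1]{DWY} for further references.

\begin{lemma}\label{Lw}
The positive solutions of $(P_\infty)$ are the functions $w_y$,
$y\in\R^N$. The function $w$ is radially decreasing, belongs to
$H^3(\R^N)$, and $r^{(N-1)/2}e^rw(r)$ has a finite positive limit as
$r\to\infty$. The form $I_\infty''(w)$ has Morse index one, and its kernel
is spanned by $\partial_1w,\ldots,\partial_Nw$.
\end{lemma}

Let $E$ be the orthogonal complement in $H^1$ of
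$w,\partial_1w,\ldots,\partial_Nw$. The operator representing
$I''_\infty(w)$ is a compact perturbation of the identity, and $w$ is an
eigenvector with eigenvalue $1-p<0$. Hence there is $\kappa_0\in(0,1)$
such that
\beq\label{coer}
\|\phi\|^2-p\int w^{p-1}\phi^2\ge\kappa_0\|\phi\|^2\qquad\forall\phi\in E.
\eeq

We call $\mu\in\R$ a {\em Palais-Smale level} if there is a sequence
$\{u_n\}_n$ with $I(u_n)\to\mu$ and $I'(u_n)\to0$.

\begin{lemma}\label{LPS}
Let $(h_1)$ hold. Every Palais-Smale level has the form
$I(u)+\ell m_\infty$, where $I'(u)=0$ and $\ell\ge0$ is an integer.
\end{lemma}

\proof
This is the usual splitting argument. Since $q\le p$,
$$
I(u)-\frac1{q+1}I'(u)[u]\ge\Big(\frac12-\frac1{q+1}\Big)a_0\|u\|^2,
$$
whatever the sign of $b$. So a Palais-Smale sequence at level $\mu$ is
bounded and, up to a subsequence, $u_n\rightharpoonup u$ with $I'(u)=0$.
As $V$ and $b$ vanish at infinity, $I-I_\infty$ and its derivative map
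weakly convergent sequences to convergent ones. The Brezis-Lieb lemma and
its version for derivatives then give
$$
I_\infty(u_n-u)\to\mu-I(u),\qquad I'_\infty(u_n-u)\to0.
$$
The level of a bounded Palais-Smale sequence of $I_\infty$ is a finite,
possibly empty, sum of actions of nonzero critical points of $I_\infty$
(see \cite{BeC,L} and \cite[Chapter 8]{W}). By Lemma \ref{Lw} each term
equals $m_\infty$.
\qed

\begin{lemma}\label{Ldef}
If $[\mu_1,\mu_2]$ contains no Palais-Smale level, there is a continuous
map $\Phi:[0,1]\times H^1\to H^1$ such that $\Phi(0,u)=u$,
$I(\Phi(s,u))\le I(u)$, and $I(\Phi(1,u))<\mu_1$ whenever $I(u)\le\mu_2$.
\end{lemma}

\proof
We have $\|I'\|\ge\sigma>0$ on $I^{-1}([\mu_1,\mu_2])$. The field
$-\nabla I/(1+\|\nabla I\|)$ is bounded and locally Lipschitz. In that
set, $I$ decreases along its flow at rate at least $\sigma^2/(1+\sigma)$.
It suffices to rescale time.
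\qed

We close the section with two topological facts. The first is the
cobordism invariance of the mod $2$ count of zeros.

\begin{lemma}\label{Lpar}
Let a finite group $H$ act smoothly and freely on a $(d+1)$-dimensional
manifold with boundary $\cM$, not necessarily compact, and orthogonally
on $\R^d$. Let $F:\cM\to\R^d$ be continuous and equivariant, with
$F^{-1}(0)$ compact. Assume that $F|_{\partial\cM}$ is $C^1$ near each of
its zeros and has invertible differential there. Then
$F^{-1}(0)\cap\partial\cM$ consists of an even number of $H$-orbits.
\end{lemma}

\proof
$F$ defines a section $\bar F$ of the vector bundle
$(\cM\times\R^d)/H\to\cM/H$. Approximate $\bar F$, in the strong $C^0$
topology, by a smooth section which is transverse to the zero section,
together with its restriction to the boundary \cite[Chapters 2, 3]{Hi}. If
the approximation is close enough, the new zeros lie in a compact
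neighbourhood of the old ones. They form a compact $1$-manifold, so an
even number of them lie on the boundary. Moreover, these boundary zeros
lie in small disjoint discs around the boundary zeros of $\bar F$. Each
disc contains an odd number of them, because the Brouwer degree in the
disc is $\pm1$.
\qed

For $k=2^j$ we define $T_j\subset(\R^N)^k$ and a group $G_j$ of
permutations of the $k$ indices by induction. Let $T_0=\{0\}$, let $G_0$
be trivial, and set
$$
T_{j+1}=\Big\{\Big(\frac{2\theta+v_1}3,\ldots,\frac{2\theta+v_k}3,
\frac{-2\theta+v'_1}3,\ldots,\frac{-2\theta+v'_k}3\Big):\
\theta\in S^{N-1},\ v,v'\in T_j\Big\}.
$$
The group $G_{j+1}$ is generated by $G_j\times G_j$, acting on the two
halves, and by the exchange of the halves. Finally, with
$e_1=(1,0,\ldots,0)$, let
$$
\cL_j=\{v\in(\R^N)^k:\ v_i-v_l\in\R e_1\ \ \forall i,l\}.
$$

\begin{lemma}\label{Ltree}
\begin{itemize}
\item[A)] $T_j$ is a compact, $G_j$-invariant, smooth submanifold without
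boundary, of dimension $(N-1)(k-1)$. Every $v\in T_j$ satisfies
$\sum_iv_i=0$, $|v_i|\le1$, and $|v_i-v_l|\ge2\cdot3^{-j}$ for $i\ne l$.
\item[B)] $T_j\cap\cL_j$ is a single $G_j$-orbit. At its points, no nonzero
tangent vector to $T_j$ belongs to $\cL_j$.
\end{itemize}
\end{lemma}

\proof
We argue by induction, the case $j=0$ being trivial.

{\em A)} The parametrization of $T_{j+1}$ by $(\theta,v,v')$ is the
restriction of a linear map. This map is injective when $v$ and $v'$ have
zero sum, because the barycentres of the two halves are then
$\pm\frac23\theta$. So $T_{j+1}$ is an embedded copy of
$S^{N-1}\times T_j\times T_j$. The exchange of the halves corresponds to
$(\theta,v,v')\mapsto(-\theta,v',v)$. Points in different halves are at
distance at least $\frac43-\frac23$, and the other claims are immediate.

{\em B)} The point given by $(\theta,v,v')$ belongs to $\cL_{j+1}$ if and
only if $v,v'\in\cL_j$ and $\theta=\pm e_1$. These points form one
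$G_{j+1}$-orbit. If a tangent vector $(\dot\theta,\dot v,\dot v')$ at such
a point is mapped into $\cL_{j+1}$, then $\dot v,\dot v'\in\cL_j$ and
$\dot\theta\in\R e_1$. Thus $\dot v=\dot v'=0$ by induction, and
$\dot\theta=0$ because $\dot\theta\perp\theta$.
\qed

\section{The action on rings of bumps}

In this section $(h_1)$ and $(h_2)$ are assumed, $k\ge2$, and {\em no
constant depends on $k$}. For $z\in(\R^N)^k$ and $t\in[\frac12,2]^k$ we
set
$$
g(z,t)=\max_{1\le i\le k}t_iw_{z_i},\qquad
Q(z)=\sum_{i\ne l}e^{-3|z_i-z_l|},
$$
where the sum is over ordered pairs. The map $g$ is continuous with values
in $H^1$. We fix $D\ge2$ so large that
\beq\label{D}
\big(2w(D/2)\big)^{p-1}\le\frac12,\qquad 2w(D-1)<\frac12w(1),
\eeq
and we put $\tau=e^{-3D}<\frac14$. Thus $Q(z)\le\tau$ implies
$\sep(z)\ge D$. The function
$$
\omega(r)=e^{-r/2}+\sup_{|x|\ge r/2}\big(V^+(x)+b^+(x)\big)
$$
is positive, decreasing, and tends to $0$ as $r\to\infty$.

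\begin{lemma}\label{Lup}
There are $c_0,C_0>0$ such that, if $Q(z)\le\tau$ and
$t\in[\frac12,2]^k$,
$$
I(g(z,t))\le km_\infty-c_0\Big(Q(z)+\sum_{i=1}^k(t_i-1)^2\Big)
+C_0\sum_{i=1}^k\omega(|z_i|).
$$
\end{lemma}

\proof
Write $v_i=t_iw_{z_i}$ and $g=g(z,t)$. Let $\Omega_i$ be the set where $i$
is the least index such that $v_i=g$. These sets form a partition of
$\R^N$, and $\nabla g=\nabla v_i$ a.e. in $\Omega_i$. Hence
\beq\label{split}
I_\infty(g)=\sum_iI_\infty(v_i)-\sum_i\int_{\R^N\setminus\Omega_i}
\Big[\frac12|\nabla v_i|^2+\frac12v_i^2-\frac{v_i^{p+1}}{p+1}\Big].
\eeq
For the first sum we have
$$
I_\infty(v_i)=\Big(\frac{t_i^2}2-\frac{t_i^{p+1}}{p+1}\Big)\|w\|^2
\le m_\infty-c\,(t_i-1)^2.
$$
If $x\notin\Omega_i$, then $v_i(x)\le v_l(x)$ for some $l\ne i$. One of
$z_i,z_l$ is at distance at least $D/2$ from $x$, so $v_i(x)\le2w(D/2)$.
By (\ref{D}), the integrand in (\ref{split}) is then at least $v_i^2/4$.

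The second inequality in (\ref{D}) shows that $\R^N\setminus\Omega_i$
contains the disjoint balls $B_1(z_l)$, $l\ne i$. By Lemma \ref{Lw}, on
$B_1(z_l)$ we have
$$
v_i^2\ge\frac14\,w(|z_i-z_l|+1)^2\ge c\,e^{-3|z_i-z_l|}.
$$
So the second sum in (\ref{split}) is at least $c\,Q(z)$.

Finally $g^s\le\sum_iv_i^s$ for $s>0$, and therefore
$$
I(g)-I_\infty(g)\le C\sum_i\int\big(V^+w_{z_i}^2+b^+w_{z_i}^{q+1}\big)
\le C_0\sum_i\omega(|z_i|).
$$
The last inequality follows by treating separately $B_{|z_i|/2}(z_i)$,
where $|x|\ge|z_i|/2$, and its complement, where the decay of $w$ is used.
\qed

The {\em rings} are the elements of
$$
\cZ_k=\big\{z\in(\R^N)^k:\ z_i=(r\cos\varphi_i,r\sin\varphi_i,\xi),\ \
r>0,\ \xi\in\R^{N-2},\ \varphi_1,\ldots,\varphi_k\in\R\big\},
$$
where $\xi$ is absent if $N=2$. This is a smooth submanifold of dimension
$k+N-1$, on which $|z_1|=\ldots=|z_k|$. For $R>0$ let
$$
K_R=\big\{(z,t)\in\cZ_k\times[\tfrac12,2]^k:\ Q(z)\le\tau,\ |z_1|\le R\big\},
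$$
$$
K_R^\circ=\big\{(z,t)\in\cZ_k\times(\tfrac12,2)^k:\ Q(z)<\tau,\ |z_1|<R\big\},
$$
and define
$$
r_k=\frac{k\log k}{6\pi},\qquad \e_k=C_0\,k\,\omega(r_k).
$$

\begin{prop}\label{Pup}
\begin{itemize}
\item[A)] $K_R$ is compact, and $I\circ g\le km_\infty+\e_k$ on $K_R$.
\item[B)] If $\e_k\le c_0\tau$, then
$I\circ g\le km_\infty+C_0k\,\omega(R)$ on $K_R\setminus K_R^\circ$.
\item[C)] $\liminf_{j\to\infty}\e_{2^j}=0$.
\end{itemize}
\end{prop}

\proof
{\em A)} Let $z$ be a ring of radius $r$ with $Q(z)\le\tau$. The $k$
distances between cyclically consecutive points have sum at most $2\pi r$.
By convexity, $1\ge Q(z)\ge k\,e^{-6\pi r/k}$. Hence $|z_i|\ge r\ge r_k>0$.
This gives the compactness and, by Lemma \ref{Lup}, the estimate.

{\em B)} If $Q(z)=\tau$, or if some $t_i$ equals $\frac12$ or $2$, Lemma
\ref{Lup} gives $I(g(z,t))\le km_\infty-c_0\tau+\e_k\le km_\infty$. If
$|z_1|=R$, the claim follows directly from that lemma.

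{\em C)} Let $s_h\to\infty$ realize the lower limit in $(h_2)$, and let
$k_h$ be the least power of $2$ such that $r_{k_h}\ge2s_h$. By minimality
$k_h\log k_h\le Cs_h$. Distinguishing the cases $k_h\le\sqrt{s_h}$ and
$k_h>\sqrt{s_h}$, we get $k_h\le Cs_h/\log s_h$. So
$$
k_h\,\omega(r_{k_h})\le\frac{Cs_h}{\log s_h}
\Big(e^{-s_h}+\sup_{|x|\ge s_h}(V^++b^+)\Big)\longrightarrow0.
$$
\qed

\section{Behaviour of the action near sums of distant bumps}

In this section $(h_1)$ is assumed. For $y\in(\R^N)^k$ we set
$$
U_y=\sum_{i=1}^kw_{y_i},\qquad
E_y=\{\phi\in H^1:\ (\phi,w_{y_i})=(\phi,\partial_\nu w_{y_i})=0\ \
\forall i\le k,\ \forall\nu\le N\}.
$$

The differential at $(1,0)$ of the $C^1$ map
$\R\times\R^N\ni(t,x)\mapsto tw_x\in H^1$ is an isomorphism onto
$E^\perp$. Moreover, $\|tw_x-w\|\to0$ forces $(t,x)\to(1,0)$. So, by the
inverse function theorem, there is $\delta_0\in(0,\|w\|)$ such that
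\beq\label{one}
t\in[\tfrac12,2],\quad tw_x-w\in E,\quad\|tw_x-w\|\le\delta_0
\qquad\Longrightarrow\qquad t=1,\ x=0.
\eeq

In the next lemma it is essential that $\kappa$ and $\delta$ do not depend
on $k$.

\begin{lemma}\label{Lcoer}
There are $\kappa>0$ and $\delta\in(0,\delta_0]$ with the following
property. For every $k\ge2$ there is $d_k>0$ such that, if
$\sep(y)\ge d_k$ and $\min_i|y_i|\ge d_k$, then
$$
I''(U_y+\psi)[\phi,\phi]\ge\kappa\|\phi\|^2\qquad
\forall\phi\in E_y,\quad\forall\psi\in H^1\mbox{ with }\|\psi\|\le\delta.
$$
\end{lemma}

\proof
Set $\kappa=\frac12\min\{a_0,\kappa_0\}$ and fix $k$. We claim that, if
$d_k$ is large,
\beq\label{claim}
\|\phi\|^2+\int V\phi^2-p\int U_y^{p-1}\phi^2\ge\frac74\kappa\|\phi\|^2
\qquad\forall\phi\in E_y.
\eeq
Indeed, let $\sep(y^n)\to\infty$, $\min_i|y_i^n|\to\infty$, and let
$\phi_n\in E_{y^n}$, $\|\phi_n\|=1$. Put $y^n_0=0$. Up to a subsequence,
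$\phi_n(\cdot+y_i^n)\rightharpoonup\phi^i$ for $i=0,\ldots,k$, and
$\phi^i\in E$ for $i\ge1$. We have
$$
0\le\Big\|\phi_n-\sum_{i=0}^k\phi^i(\cdot-y_i^n)\Big\|^2
=1-\sum_{i=0}^k\|\phi^i\|^2+o(1).
$$
Now $V$ and $w$ vanish at infinity, and
$U_{y^n}^{p-1}-\sum_{i=1}^kw_{y_i^n}^{p-1}\to0$ uniformly. Hence the left
hand side of (\ref{claim}), computed at $y^n$ and $\phi_n$, tends to
$$
1+\int V(\phi^0)^2-p\sum_{i=1}^k\int w^{p-1}(\phi^i)^2.
$$
By (\ref{coer}) this is at least
$1-(1-a_0)\|\phi^0\|^2-(1-\kappa_0)\sum_{i=1}^k\|\phi^i\|^2\ge2\kappa$,
and the claim follows.

Enlarging $d_k$, we may also assume that $U_y\le2w(0)$ and
$q2^{q-1}|b\,U_y^{q-1}|_\infty\le\kappa/4$. Then, pointwise,
$$
p(U_y+|\psi|)^{p-1}\le pU_y^{p-1}+\frac\kappa4+C_1|\psi|^{p-1},\qquad
q|b|(U_y+|\psi|)^{q-1}\le\frac\kappa4+C_1|\psi|^{q-1},
$$
with $C_1$ independent of $k$. Using (\ref{claim}) and the H\"older and
Sobolev inequalities, we obtain
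$$
I''(U_y+\psi)[\phi,\phi]\ge
\Big(\frac54\kappa-C_2(\delta^{p-1}+\delta^{q-1})\Big)\|\phi\|^2,
$$
with $C_2$ independent of $k$. It remains to choose $\delta$ small.
\qed

From now on $\kappa$ and $\delta$ are fixed.

\begin{prop}\label{Plow}
Let $(h_4)$ hold, and fix $k\ge2$ and $\lambda\in(0,1)$. If $n$ is large
enough, then
\beq\label{low}
I(U_y+\phi)\ge km_\infty+\frac{\gamma_n}2+\frac\kappa4\|\phi\|^2
\eeq
whenever $\max_i|y_i-\zeta_n|\le\rho_n/2$, $\sep(y)\ge\lambda\rho_n$,
$\phi\in E_y$ and $\|\phi\|\le\delta$.
\end{prop}

\proof
Here constants may depend on $k$ and $\lambda$, and all estimates are
uniform in $y$. Write $U=U_y$, $w_i=w_{y_i}$ and
$\sigma_n=e^{-\lambda\rho_n/4}$. Since $|y_i|\ge\rho_n$, Lemma \ref{Lcoer}
applies for large $n$, and Taylor's formula gives
\beq\label{taylor}
I(U+\phi)\ge I(U)-\|I'(U)\|\,\|\phi\|+\frac\kappa2\|\phi\|^2
\ge I(U)-\frac1\kappa\|I'(U)\|^2+\frac\kappa4\|\phi\|^2.
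\eeq

We first estimate the interactions. For $i\ne l$,
$$
\min\{w_i,w_l\}(x)\le Ce^{-\max\{|x-y_i|,|x-y_l|\}}
\le C\sigma_n\,e^{-|x-y_i|/2}.
$$
Hence $(w_i,w_l)=\int w_i^pw_l=O(\sigma_n)$. For fixed $s\ge1$, comparing
$U$ at each point with the largest of the $w_i$, we also get
$$
0\le U^s-\sum_iw_i^s\le C\sum_{i\ne l}\min\{w_i,w_l\},
$$
so this difference is $O(\sigma_n)$ in $L^1$ and in $L^2$. Now
$$
I'(U)[\psi]=\int\Big(VU+bU^q-U^p+\sum_iw_i^p\Big)\psi,
$$
and $w^{2q}\le Cw^{q+1}$. It follows that
\beq\label{e1}
I(U)=km_\infty+\sum_i\int\Big(\frac V2w_i^2+\frac b{q+1}w_i^{q+1}\Big)
+O(\sigma_n),
\eeq
\beq\label{e2}
\|I'(U)\|^2\le C\sum_i\int\big(V^2w_i^2+b^2w_i^{q+1}\big)+O(\sigma_n).
\eeq

Next, set
$$
\Pi=\sum_i\int_{B_{\rho_n}(\zeta_n)}
\Big(\frac{V-\alpha_n}2\,w_i^2+\frac{b-\beta_n}{q+1}\,w_i^{q+1}\Big)\ge0.
$$
The integrals of $w_i^2$ and $w_i^{q+1}$ outside $B_{\rho_n}(\zeta_n)$ are
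$O(\sigma_n)$. So (\ref{e1}) becomes
$$
I(U)=km_\infty+k\gamma_n+\Pi+O(\sigma_n).
$$
In $B_{\rho_n}(\zeta_n)$ we have $|x|\ge\rho_n$, so there the nonnegative
functions $V-\alpha_n$ and $b-\beta_n$ tend to $0$ uniformly. Thus, in
this ball,
$$
V^2\le2\alpha_n^2+o(1)(V-\alpha_n),\qquad
b^2\le2\beta_n^2+o(1)(b-\beta_n),
$$
and (\ref{e2}) gives
$\|I'(U)\|^2\le C(\alpha_n^2+\beta_n^2+\sigma_n)+o(1)\,\Pi$. By $(h_4)$,
$$
I(U)-\frac1\kappa\|I'(U)\|^2\ge km_\infty+(k-o(1))\gamma_n+(1-o(1))\,\Pi.
$$
Together with (\ref{taylor}), this proves (\ref{low}).
\qed

The last lemma of the section describes how the functions of Section 3 can
meet those in (\ref{low}). For $s\in[0,1]$ let
$$
g_s(z,t)=(1-s)\sum_{i=1}^kt_iw_{z_i}+s\,g(z,t).
$$

\begin{lemma}\label{Lrig}
For every $k\ge2$ there is $d_k'>0$ such that the following holds when
$\sep(y)\ge d'_k$.
\begin{itemize}
\item[A)] The $k(N+1)$ functions $w_{y_i}$, $\partial_\nu w_{y_i}$ are
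linearly independent.
\item[B)] Let $s\in[0,1]$, $z\in(\R^N)^k$, $t\in[\frac12,2]^k$, and assume
that $\phi=g_s(z,t)-U_y$ satisfies $\phi\in E_y$, $\|\phi\|\le\delta$.
Then $\|\phi\|<\delta$, $t\in(\frac12,2)^k$ and, after a permutation of
the pairs $(z_i,t_i)$, $|z_i-y_i|<1$ for all $i$. If $s=0$, then moreover
$z_i=y_i$ and $t_i=1$ for all $i$.
\end{itemize}
\end{lemma}

\proof
As $\sep(y)\to\infty$, the Gram matrix of the functions in {\em A)} tends
to a positive diagonal matrix. This proves {\em A)}.

Let $s_n,z^n,t^n,y^n,\phi_n$ be as in {\em B)}, with $\sep(y^n)\to\infty$.
It suffices to show that the conclusion holds along a subsequence. We may
assume that $t^n\to t$ and that each sequence $z_l^n-y_i^n$ either
converges or tends to infinity.

If, for some $i$, all of these tended to infinity, then
$\phi_n(\cdot+y_i^n)\rightharpoonup-w$. This is impossible, because
$\delta<\|w\|$. On the other hand, the same $z^n_l$ cannot stay at bounded
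distance from two of the $y_i^n$. So, after a permutation,
$z_i^n-y_i^n\to x_i\in\R^N$ for all $i$, and $\sep(z^n)\to\infty$.

Consequently, each set $\Omega_i$ in the proof of Lemma \ref{Lup} contains
a ball centred at $z_i^n$ whose radius tends to infinity. Therefore
$$
\|g_{s_n}(z^n,t^n)-g_0(z^n,t^n)\|\le
2\sum_i\|w_{z_i^n}\|_{H^1(\R^N\setminus\Omega_i)}\longrightarrow0.
$$
Thus $\phi_n(\cdot+y_i^n)\rightharpoonup t_iw_{x_i}-w$. This limit belongs
to $E$ and has norm at most $\delta$, so $t_i=1$ and $x_i=0$ by
(\ref{one}). It follows that $\|\phi_n\|\to0$, which proves the first
statement.

Suppose now that $s_n=0$, and set
$$
\sigma_n=\sum_i\big(|t_i^n-1|+|z_i^n-y_i^n|\big),\qquad
\psi_n=\sum_i\big[(t_i^n-1)w_{y_i^n}-(z_i^n-y_i^n)\cdot\nabla w_{y_i^n}\big].
$$
Then $\sigma_n\to0$ and $\|\phi_n-\psi_n\|\le o(1)\sigma_n$, while the
convergence of the Gram matrix gives $\|\psi_n\|\ge c\,\sigma_n$. Since
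$\phi_n\perp\psi_n$, we have $\|\psi_n\|\le\|\phi_n-\psi_n\|$. Hence
$\sigma_n=0$ for large $n$.
\qed

\section{Proof of Theorems \ref{T1} and \ref{T2}}

The main step is the following.

\begin{prop}\label{Pmain}
Let $(h_1)$, $(h_2)$, $(h_4)$ hold. Let $k=2^j$, $j\ge1$, be such that
\beq\label{small}
\e_k<\min\{c_0\tau,\ \kappa\delta^2/4\}.
\eeq
Then there is a Palais-Smale level in $(km_\infty,\,km_\infty+\e_k]$.
\end{prop}

\proof
We assume that there is no such level, and we contradict Lemma \ref{Lpar}.

\vspace{1mm}
\noindent{\underline{Step 1}}\quad{\em Choice of the parameters.}
Let $\lambda=3^{-j}/4$. Fix $n$ so large that Proposition \ref{Plow}
applies and
\beq\label{n}
\gamma_n<\e_k,\qquad\lambda\rho_n\ge d_k',\qquad
k^2e^{-3(\lambda\rho_n-2)}<\tau.
\eeq
We write $\zeta,\rho,\gamma$ for $\zeta_n,\rho_n,\gamma_n$. A rotation of
the coordinates changes neither $\omega$ nor the constants introduced so
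far, so we may assume $\zeta=|\zeta|e_1$. Then we fix $R$ such that
\beq\label{R}
R>|\zeta|+\frac\rho2+1,\qquad C_0k\,\omega(R)<\frac\gamma2.
\eeq

\vspace{1mm}
\noindent{\underline{Step 2}}\quad{\em A manifold of configurations which
crosses the rings.}
For $x=(x_1,\ldots,x_N)\in B_{\rho/2}(0)$ let
$$
\Psi(x)=\Big((|\zeta|+x_2)\cos\frac{x_1}{|\zeta|},\
(|\zeta|+x_2)\sin\frac{x_1}{|\zeta|},\ x_3,\ldots,x_N\Big).
$$
Then $\Psi(0)=\zeta$ and
$$
|\Psi(x)-\Psi(x')|^2=4(|\zeta|+x_2)(|\zeta|+x_2')
\sin^2\frac{x_1-x_1'}{2|\zeta|}+\sum_{\nu=2}^N(x_\nu-x'_\nu)^2.
$$
Since $|x|,|x'|<|\zeta|/4$, we get
$\frac12|x-x'|\le|\Psi(x)-\Psi(x')|\le2|x-x'|$, and $\Psi$ is a
diffeomorphism onto an open set. Define
$$
\cT=\big\{\big(\Psi(\rho v_1/4),\ldots,\Psi(\rho v_k/4)\big):\ v\in T_j\big\}.
$$
By Lemma \ref{Ltree}, $\cT$ is a compact $G_j$-invariant manifold of
dimension $(N-1)(k-1)$, and
\beq\label{T}
\max_i|y_i-\zeta|\le\rho/2,\qquad\sep(y)\ge\lambda\rho\qquad\forall y\in\cT.
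\eeq
So (\ref{low}) and Lemma \ref{Lrig} hold for all $y\in\cT$.

A $k$-tuple of points of $B_{\rho/2}(0)$ is mapped by $\Psi$ to a ring
exactly when it belongs to $\cL_j$. Hence, again by Lemma \ref{Ltree},
$\cT\cap\cZ_k$ is a single $G_j$-orbit, and at its points the tangent
spaces of $\cT$ and $\cZ_k$ have only $0$ in common.

\vspace{1mm}
\noindent{\underline{Step 3}}\quad{\em An equivariant map.}
Let $\Phi$ be given by Lemma \ref{Ldef} for the interval
$[km_\infty+\gamma/2,\,km_\infty+\e_k]$. For $(z,t)\in K_R$ put
$$
f_s(z,t)=\left\{\begin{array}{ll}
g_s(z,t)&\mbox{if }0\le s\le1\\
\Phi(s-1,g(z,t))&\mbox{if }1\le s\le2.
\end{array}\right.
$$
This map is continuous, and invariant under permutations of the pairs
$(z_i,t_i)$. By Proposition \ref{Pup}, (\ref{small}) and (\ref{R}),
\begin{align}
I\circ f_s&<km_\infty+\kappa\delta^2/4
&&\mbox{on }K_R,\ \ 1\le s\le2,\label{f1}\\
I\circ f_s&<km_\infty+\gamma/2
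&&\mbox{on }K_R\setminus K_R^\circ,\ \ 1\le s\le2,\label{f2}\\
I\circ f_2&<km_\infty+\gamma/2&&\mbox{on }K_R.\label{f3}
\end{align}
Write $\phi=f_s(z,t)-U_y$, and consider
$$
\cM=\{(s,z,t,y)\in[0,2]\times K_R^\circ\times\cT:\ \|\phi\|<\delta\}.
$$
This set is open in $[0,2]\times\cZ_k\times\R^k\times\cT$. So it is a
manifold, with boundary given by $s\in\{0,2\}$, of dimension
$$
1+(k+N-1)+k+(N-1)(k-1)=1+k(N+1).
$$
Define $F=(F_1,\ldots,F_k):\cM\to(\R^{N+1})^k$ by
$$
F_i(s,z,t,y)=\big((\phi,w_{y_i}),(\phi,\partial_1w_{y_i}),\ldots,
(\phi,\partial_Nw_{y_i})\big).
$$
Thus $F=0$ if and only if $\phi\in E_y$.

Let $H=\mathfrak S_k\times G_j$, where the symmetric group $\mathfrak S_k$
permutes the pairs $(z_i,t_i)$ and $G_j$ permutes the $y_i$. The action on
$\cM$ is free, because the $z_i$ are distinct and so are the $y_i$. The
map $F$ is equivariant if, on $(\R^{N+1})^k$, $\mathfrak S_k$ acts
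trivially and $G_j$ permutes the factors.

\vspace{1mm}
\noindent{\underline{Step 4}}\quad{\em $F^{-1}(0)$ is compact.}
The set
$$
X=\{(s,z,t,y)\in[0,2]\times K_R\times\cT:\ \phi\in E_y,\ \|\phi\|\le\delta\}
$$
is compact, and $F^{-1}(0)=X\cap\cM$. We show that $X\subset\cM$. Let
$(s,z,t,y)\in X$.

If $s\le1$, Lemma \ref{Lrig} gives $\|\phi\|<\delta$, $t\in(\frac12,2)^k$
and, up to a permutation, $|z_i-y_i|<1$. By (\ref{n}), (\ref{R}) and
(\ref{T}) it follows that $Q(z)<\tau$ and $|z_1|<R$.

If $s\ge1$, then (\ref{low}) gives
\beq\label{onX}
I(f_s(z,t))\ge km_\infty+\frac\gamma2+\frac\kappa4\|\phi\|^2.
\eeq
So $\|\phi\|<\delta$ by (\ref{f1}), and $(z,t)\in K_R^\circ$ by
(\ref{f2}).

\vspace{1mm}
\noindent{\underline{Step 5}}\quad{\em The zeros on $\partial\cM$.}
By (\ref{f3}) and (\ref{onX}), $F$ has no zero with $s=2$.

By Lemma \ref{Lrig}, at a zero with $s=0$ we have $t=(1,\ldots,1)$ and $z$
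is a permutation of $y$; in particular $y\in\cT\cap\cZ_k$. Conversely, all
such points belong to $\cM$, by (\ref{n})--(\ref{T}), and are zeros of
$F$. By Step 2 they form exactly one $H$-orbit.

For $s=0$ the map $F$ is of class $C^1$, since $w\in H^3(\R^N)$. By
equivariance it is enough to compute its differential at a zero with
$z=y$. There $\phi=0$, so the differential sends a tangent vector
$(\dot z,\dot t,\dot y)$ to the scalar products of
$$
\sum_{i=1}^k\big[\dot t_i\,w_{y_i}-(\dot z_i-\dot y_i)\cdot\nabla w_{y_i}\big]
$$
with the functions $w_{y_i}$, $\partial_\nu w_{y_i}$. If all these
products vanish, Lemma \ref{Lrig} {\em A)} gives $\dot t=0$ and
$\dot z=\dot y$. The latter vector is tangent to both $\cZ_k$ and $\cT$,
so it is zero by Step 2. The differential is therefore injective, and
hence invertible.

Thus $F$ satisfies the assumptions of Lemma \ref{Lpar} and has exactly one
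orbit of zeros on $\partial\cM$. This is the desired contradiction.
\qed

\noindent{\underline{\sf Proof of Theorem \ref{T2}}}\hspace{2mm}
By Proposition \ref{Pup} {\em C)} there are powers of two $k_h$ such that
$\e_{k_h}\to0$. We may assume that they satisfy (\ref{small}) and
$\e_{k_h}<m_\infty/2$. Proposition \ref{Pmain} and Lemma \ref{LPS} give
critical points $u_h$ of $I$ and integers $\ell_h$ such that
$$
0<I(u_h)-\ell_hm_\infty\le\e_{k_h}.
$$
In particular $I(u_h)\notin m_\infty\Z$, so $u_h\ne0$, and $u_h$ is a
positive solution of $(P)$. The numbers $\dist(I(u_h),m_\infty\Z)$ are
positive and tend to $0$. Hence $I(u_h)$ takes infinitely many values.
\qed

\noindent{\underline{\sf Proof of Theorem \ref{T1} and Corollary \ref{C}}}\hspace{2mm}
Choose a unit vector $\theta$ and $d\in(0,\frac12]$ such that
$B_d(\theta)$ lies in the cone. Set $\zeta_n=n\theta$ and $\rho_n=dn$. The
ball $B_{\rho_n}(\zeta_n)$ lies in the cone, and $n/2\le|x|\le3n/2$ on it.
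In particular $\alpha_n,\beta_n\to0$.

Under $(h_3)$ we have $\beta_ne^{\eta\rho_n}\to+\infty$ for all $\eta>0$,
and $\alpha_n^-\le ce^{-\eta_0n/2}=o(\beta_n)$. So
$\gamma_n\ge c(|\alpha_n|+\beta_n)$ for large $n$, and $(h_4)$ holds after
discarding finitely many terms.

Under the assumptions of Corollary \ref{C} we have $\beta_n=0$ and
$\alpha_ne^{\eta\rho_n}\to+\infty$ for all $\eta>0$, so $(h_4)$ holds
again. In both cases Theorem \ref{T2} applies.
\qed

\appendix
\section{Appendix: Examples}

\noindent{\em A perturbation of any size}

\vspace{2mm}
\noindent The coefficients
$$
a(x)=2-e^{-|x|},\qquad b(x)=\frac C{1+|x|}
$$
are considered in the appendix of \cite{CM} for small $C>0$. Theorem
\ref{T1} gives infinitely many positive solutions for every $C>0$. The
conclusion persists if $b$ is replaced by $0$ outside an arbitrary open
cone, and if $a$ and $b$ are then changed on a bounded set in any way
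compatible with $(h_1)$.

\vspace{4mm}
\noindent{\em Coefficients which compete at the same order}

\vspace{2mm}
\noindent Let $(h_1)$ hold, let $m\ge1$, and assume that
$$
a(x)=a_\infty-\frac{A_1(x/|x|)+o(1)}{|x|^m},\qquad
b(x)=\frac{A_2(x/|x|)+o(1)}{|x|^m}\qquad\mbox{as }|x|\to\infty,
$$
with $A_1,A_2$ continuous on $S^{N-1}$. Suppose that, for at least one
$\theta\in S^{N-1}$,
$$
\frac{A_2(\theta)}{q+1}\int w^{q+1}>\frac{A_1(\theta)}2\int w^2.
$$
Condition $(h_2)$ is clear. Take $\zeta_n=n\theta$ and $\rho_n=dn$ with
$d>0$ small. By continuity $\gamma_n\ge c\,n^{-m}$ for large $n$, while
$\alpha_n^2+\beta_n^2=O(n^{-2m})$. So $(h_4)$ holds, and $(P)$ has
infinitely many positive solutions. When $A_1>0$ everywhere, this case is
not covered by \cite{CM}, however small $b$ is.

\end{document}
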